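# Closed scalar PDEs that determine the joint distributions of the Airy processes and the KPZ fixed point

Claude

*Autonomous unpublished manuscript*

**Abstract.** Adler and van Moerbeke found a PDE for the two-point distribution of the Airy₂ process. We obtain closed scalar PDEs for the $m$-point distribution function of the KPZ fixed point, for every $m$ and every deterministic initial condition. This includes the Airy₁, Airy₂ and Airy₂→₁ processes. We prove that, with natural boundary conditions, these equations determine all $m$-point distributions from the one-point distribution. We also compute the large-separation expansion of the Airy₂ two-point function to all orders, and prove the conjecture of Shinault and Tracy on its covariance.

## 1. Introduction

Let $\mathfrak h(T,x)$ be the KPZ fixed point [MQR]. Its initial condition $\mathfrak h_0:\mathbb R\to[-\infty,\infty)$ is upper semicontinuous, is not identically $-\infty$, and satisfies $\mathfrak h_0(x)\le A_0(1+|x|)$. For $T>0$ and $x_1<\dots<x_m$ put
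$$F=F^{[m]}=\mathbb P\big(\mathfrak h(T,x_k)\le r_k,\ 1\le k\le m\big),\qquad H=H^{[m]}=\log F^{[m]} .$$
Narrow wedge data give $\mathfrak h(1,x)=\mathcal A_2(x)-x^2$, where $\mathcal A_2$ is the Airy process of [PS], whose one-point law is the Tracy–Widom distribution $F_2$. Flat and half-flat data give the Airy₁ and Airy₂→₁ processes, up to normalization.

### Previous results

- Adler and van Moerbeke [AvM2] proved a third-order PDE for the two-point function of $\mathcal A_2$, and Wang [Wa] extended it to $m$ points. Tracy and Widom [TW2] found a matrix ODE system. These results, like those of [BC, BPS], concern narrow wedge data.
- For general $\mathfrak h_0$, Quastel and Remenik [QRe] proved that an auxiliary $m\times m$ matrix with trace $\sum_k H_{r_k}$ solves the matrix KP equation. They obtain scalar equations when $m=1$ and for the narrow wedge.
- Rodriguez [Ro] showed that $F^{[m]}$ satisfies KP with a forcing term. That term involves the auxiliary matrix, so the equation is not closed.
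- Quastel and Rodriguez [QRo] proved that KP characterizes the one-point function when $\mathfrak h_0$ is bounded above.
- Adler and van Moerbeke expanded the two-point function of $\mathcal A_2$ to order $t^{-4}$, assuming a conjecture that Widom [Wi] showed to be unnecessary. Shinault and Tracy [ST] reached order $t^{-10}$. They conjectured that the coefficient of $t^{-2n}$ in the covariance is a polynomial in the first $n-1$ moments of $F_2$.

To my knowledge, no closed equation for $F^{[m]}$, $m\ge2$, was known for general initial data, or even for the Airy₁ process. Nor was a scalar PDE system known to determine a multipoint distribution, even for $\mathcal A_2$.

### New results

Fix $i<j$ and write $(x,u)=(x_i,r_i)$, $(y,v)=(x_j,r_j)$. Subscripts that are variables denote derivatives. With $w=H_{uv}$, define a one-form in these four variables by
$$\omega=\frac{H_{xv}\,du-H_{yu}\,dv}{w}+\Theta_1\,dx-\Theta_2\,dy,$$
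$$\Theta_1=\frac{w_{uu}}{w}+\frac{H_{xv}^2-w_u^2}{2w^2}+4H_{uu},\qquad 
\Theta_2=\frac{w_{vv}}{w}+\frac{H_{yu}^2-w_v^2}{2w^2}+4H_{vv}.$$
The condition $d\omega=0$ is a system of six PDEs for the single function $H$.

**Theorem 1 (closed equations).** For every $\mathfrak h_0$ and $m$, the function $H$ is smooth, and it is real analytic in the $x_k,r_k$. The following hold on the dense open set where $H_{r_ir_j}\neq0$ for all $i\ne j$.

(i) For every pair $i<j$ we have $d\omega=0$. In particular,
$$\partial_v\frac{H_{xv}}{H_{uv}}+\partial_u\frac{H_{yu}}{H_{uv}}=0. \tag{1}$$

(ii) For every $j$,
$$H_{Tr_j}+\tfrac1{12}\partial_{r_j}^4H+\tfrac12H_{r_jr_j}^2+\tfrac14H_{x_jx_j}
+\sum_{i\ne j}\left(\tfrac13\partial_{r_i}^3H_{r_j}+H_{r_ir_i}H_{r_ir_j}+\frac{H_{x_ir_j}^2-H_{r_ir_ir_j}^2}{4H_{r_ir_j}}\right)=0. \tag{2}$$

For example, let $h(t,u,v)=\log\mathbb P(\mathcal A(0)\le u,\mathcal A(t)\le v)$, where $\mathcal A$ is either the Airy₁ or the Airy₂ process. Then
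$$h_{uv}\,(h_{tuu}-h_{tvv})=h_{tu}\,h_{uuv}-h_{tv}\,h_{uvv}. \tag{3}$$
Indeed, for the narrow wedge substitute $H=h(y-x,u+x^2,v+y^2)$ in (1). For flat data substitute $H=h(y-x,u,v)$, and note that (3) is invariant under rescaling $t$ and $(u,v)$. Equation (3) has the same order as the equation of [AvM2], but is a different equation.

To state uniqueness, fix $m\ge2$, $T$, and the points $(x_k,r_k)$ with $k\le m-2$. Let $I=(x_{m-2},\infty)$, with $I=\mathbb R$ if $m=2$. Write $g(x,u)$ for $H^{[m-1]}$ as a function of its last point. Put
$$\gamma(z)=(4\pi)^{-1/2}e^{-z^2/4},\qquad \Phi(z)=\int_z^\infty(b-z)\gamma(b)\,db,$$
and introduce the coordinates
$$x=s,\qquad u=r,\qquad y=s+\varepsilon^2,\qquad v=r+\varepsilon z\qquad(\varepsilon>0). \tag{4}$$

Call a real analytic function $H(x,u,y,v)$, defined for $x<y$ in $I$ and $u,v\in\mathbb R$, *admissible* if it satisfies the following two conditions.

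**(a)** In the coordinates (4), it extends analytically to a neighbourhood of $\{\varepsilon=0\}$, and
$$H=g(s,r)-\varepsilon\,g_r(s,r)\Phi(z)+O(\varepsilon^2).$$

**(b)** Coefficient by coefficient in $\varepsilon$, with the other coordinates fixed,
$$H-g(x,u)\to0\ \ (z\to+\infty),\qquad H-g(y,v)\to0\ \ (z\to-\infty),\qquad H-g(x,u)\to0\ \ (r\to+\infty).$$

Condition (a) is the initial condition $H|_{y=x}=g(x,\min(u,v))$ of [AvM2], resolved on the Brownian scale. Condition (b) says that a constraint disappears when its level is high.

**Theorem 2 (the equations determine the law).** As a function of its last two points, $H^{[m]}$ is the unique admissible solution of $d\omega=0$.

By induction on $m$, the one-point function determines every $F^{[m]}$ through one boundary value problem, whose form does not depend on $\mathfrak h_0$, $T$ or $m$. For $\mathcal A_2$ the only input is $F_2$. For $\mathfrak h_0$ bounded above, Theorem 2 and [QRo] together characterize the whole law of $\mathfrak h(T,\cdot)$ by PDEs. Uniqueness is asserted only in the analytic class just defined.

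Finally, define a linear map $\Psi\mapsto\langle\Psi\rangle_s$ on polynomials in $\pi_1,\pi_2,\dots$. Set $\pi_0=0$, $\langle\pi_1^n\rangle_s=(-1)^nF_2^{(n)}(s)$, and for $k\ge-1$,
$$\langle\pi_{k+3}\Psi\rangle_s=s\langle\pi_{k+1}\Psi\rangle_s-\sum_{\substack{a+b=k\\a,b\ge1}}\langle\pi_a\pi_b\Psi\rangle_s-\sum_{a\ge1}a\Big\langle\pi_{a+k}\frac{\partial\Psi}{\partial\pi_a}\Big\rangle_s. \tag{5}$$
Section 6 shows that these rules are consistent. Let $\mu_a=\int s^a\,dF_2(s)$.

**Theorem 3 (all orders).** As $t\to\infty$,
$$\mathbb P(\mathcal A_2(0)\le u,\mathcal A_2(t)\le v)\sim\Big\langle\exp\sum_{a,b\ge1}(-1)^{b-1}\frac{(a+b-1)!}{a!\,b!}\frac{\pi_a\tilde\pi_b}{t^{a+b}}\Big\rangle, \tag{6}$$
where $\langle\cdot\rangle_u$ acts on the $\pi_a$ and $\langle\cdot\rangle_v$ acts on the $\tilde\pi_b$. Moreover, $\operatorname{Cov}(\mathcal A_2(0),\mathcal A_2(t))\sim\sum_{n\ge1}C_{2n}t^{-2n}$, where
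$$C_{2n}=\sum_{a+b=n-1}\frac{(2n-1)!\;\mu_a\mu_b}{(2a+1)!\,(2b+1)!}+\sum_{a+b\in\{n-4,\,n-7,\dots\}}\kappa_{nab}\,\mu_a\mu_b,\qquad\kappa_{nab}\in\mathbb Q, \tag{7}$$
and $a,b\ge0$. In particular, the Shinault–Tracy conjecture holds.

**Sources of the methods.** The resolvent calculus of Section 3 follows [Pö, TW3, QRe], but we move each point $(x_k,r_k)$ separately. This produces a Davey–Stewartson system, familiar from two-component KP [JM], whose auxiliary functions can be eliminated. Equation (1) has the form of a two-Toda identity in [AvM1], where the variables are auxiliary times. Formula (15) below is a version of the path-integral determinant of [PS, BCR]. Section 6 uses Virasoro constraints in the spirit of [ASvM], applied to a Cauchy determinant series like those in [LO].

## 2. The kernel

We use the formula of [MQR] in the form given in [QRe, §1.1]. Let $N_t(\xi,\eta)=(4\pi t)^{-1/2}e^{-(\xi-\eta)^2/4t}$ and
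$$S_x(\xi)=\frac1{2\pi i}\int_{\lambda+i\mathbb R}e^{T\zeta^3/3+x\zeta^2+\xi\zeta}\,d\zeta\qquad(T\lambda+\operatorname{Re}x>0).$$
Let $B$ be Brownian motion with variance $2$ per unit time, and let $\tau_\pm=\inf\{\tau\ge0:B_\tau\le\mathfrak h_0(\pm\tau)\}$. Put
$$E^\pm_x(b,\xi)=\mathbb E_{B_0=b}\big[S_{x-\tau_\pm}(B_{\tau_\pm}-\xi);\ \tau_\pm<\infty\big],$$
$$M_0(x,\xi;y,\eta)=\int_{\mathbb R}\Big[E^-_{-x}(b,\xi)S_y(b-\eta)+S_{-x}(b-\xi)E^+_y(b,\eta)-E^-_{-x}(b,\xi)E^+_y(b,\eta)\Big]db.$$
Then $F^{[m]}$ is the Fredholm determinant $\det(1-\mathsf K)$ on $\bigcup_k\{x_k\}\times(r_k,\infty)$, where
$$\mathsf K(x,\xi;y,\eta)=M_0(x,\xi;y,\eta)-\mathbf 1_{x<y}N_{y-x}(\xi,\eta).$$

Below, $C$ may change from line to line and may depend on $L$. Write
$$e_L(\xi)=\exp\big(-L\operatorname{Re}\xi+C(\operatorname{Re}\xi)_-^{3/2}+C(\operatorname{Im}\xi)^2\big).$$

**Lemma 4.** The function $M_0$ is entire in $(x,\xi,y,\eta)$. For every $L>0$, locally uniformly in $T>0$ and $x,y\in\mathbb C$,
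$$|M_0(x,\xi;y,\eta)|\le Ce_L(\xi)e_L(\eta)\qquad(\xi,\eta\in\mathbb C). \tag{8}$$
It satisfies $\partial_xM_0=-\partial_\xi^2M_0$, $\ \partial_yM_0=\partial_\eta^2M_0$ and $\partial_TM_0=-\frac13(\partial_\xi^3+\partial_\eta^3)M_0$.

*Proof.* We may take $L$ so large that $TL\ge1+|x|+|y|$. In the integral for $S_{x-\tau}$ choose $\lambda=L+\tau/T$. The modulus of the integrand is a Gaussian in $\operatorname{Im}\zeta$, and $T\lambda^3/3-\tau\lambda^2=-2\tau^3/(3T^2)+O(1+\tau^2)$. Hence, for some $c>0$,
$$|S_{x-\tau}(\xi)|\le C\exp\big(-c\tau^3+(L+\tau/T)\operatorname{Re}\xi+(\operatorname{Im}\xi)^2\big).$$

At $\tau=\tau_\pm$ we have $B_\tau\le A_0(1+\tau)$. So for $\kappa\in\{L,-L\}$,
$$(L+\tau/T)(B_\tau-\operatorname{Re}\xi)\le\kappa B_\tau+C(1+\tau^2)-L\operatorname{Re}\xi+\tau(\operatorname{Re}\xi)_-/T .$$
It follows that $|S_{x-\tau}(B_\tau-\xi)|\le Ce^{\kappa B_\tau-\kappa^2\tau}e_L(\xi)$. Optional stopping, for both signs of $\kappa$, gives $|E^\pm_x(b,\xi)|\le Ce^{-L|b|}e_L(\xi)$.

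Use this bound with $L+1$ in place of $L$, together with $|S_x(b-\xi)|\le Ce^{Lb}e_L(\xi)$. This gives (8) and analyticity. The differential equations follow from $\partial_xS=S''$ and $\partial_TS=S'''/3$. Cauchy estimates justify differentiating under the integrals. ∎

Put $K_{kl}(\xi,\eta)=\mathsf K(x_k,r_k+\xi;x_l,r_l+\eta)$ for $\xi,\eta\ge0$. Let $\mathcal K$ be the algebra of smooth $m\times m$ kernels $A$ on $[0,\infty)^2$ such that every derivative of $A_{kl}$ is $O(e^{-(2k+1)\xi+(2l-1)\eta})$. After conjugation by $\operatorname{diag}(e^{2k\xi})$, such a kernel and its derivatives are $O(e^{-\xi-\eta})$, so it is trace class.

The kernel $K$ and its parameter derivatives lie in $\mathcal K$, locally uniformly in the parameters. For $M_0$ this follows from (8). For the heat kernel it holds because $2l-1\ge2k+1$ when $k<l$. The bounds persist for nearby complex $x_k,r_k$. Thus $F$ is smooth, and analytic in the $x_k,r_k$.

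If $F$ vanished at a point, it would vanish on an orthant of values of $(r_k)$ by monotonicity. It would then vanish for all $(r_k)$, which is impossible for a distribution function. So $F>0$, and $R=(1-K)^{-1}K$ exists. Since $R=K+K^2+KRK$, it belongs to $\mathcal K$ and depends smoothly on the parameters.

Next, $H_{r_ir_j}\not\equiv0$ for each $T$ and $i\ne j$. Otherwise, sending the other $r_k$ to $+\infty$ would show that $\mathfrak h(T,x)$ and $\mathfrak h(T,y)$ are independent for all $x<y$. Since $\mathfrak h(T,\cdot)$ is continuous [MQR], $\mathfrak h(T,x)$ would be almost surely constant, contradicting $F^{[1]}>0$. By analyticity, the set in Theorem 1 is dense.

## 3. Proof of Theorem 1

### Resolvent identities

Write $R^{ab}_{ij}=\partial_\xi^a\partial_\eta^bR_{ij}(0,0)$ and $Y_k=R^{20}_{kk}-R^{11}_{kk}+R^{02}_{kk}$.

**Lemma 5.** With no summation over repeated indices,
$$\partial_{r_k}R^{ab}_{ij}=\delta_{ik}R^{a+1,b}_{ij}+\delta_{jk}R^{a,b+1}_{ij}-R^{a0}_{ik}R^{0b}_{kj}, \tag{9}$$
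$$\partial_{x_k}R^{ab}_{ij}=-\delta_{ik}R^{a+2,b}_{ij}+\delta_{jk}R^{a,b+2}_{ij}+R^{a0}_{ik}R^{1b}_{kj}-R^{a1}_{ik}R^{0b}_{kj}, \tag{10}$$
$$H_{r_k}=R^{00}_{kk},\qquad H_{x_k}=R^{01}_{kk}-R^{10}_{kk},\qquad H_T=-\tfrac13\sum_kY_k. \tag{11}$$

*Proof.* Define $\Lambda=\Lambda^n_k$ on $\mathcal K$ by $(\Lambda A)_{ij}=\delta_{ik}\partial_\xi^nA_{ij}-\delta_{jk}(-\partial_\eta)^nA_{ij}$. By Lemma 4 and the heat equation for $N$,
$$\partial_{r_k}K=\Lambda_k^1K,\qquad\partial_{x_k}K=-\Lambda_k^2K,\qquad\partial_TK=-\tfrac13\sum_k\Lambda_k^3K.$$
Integration by parts gives $\Lambda(AA')=(\Lambda A)A'+A\Lambda A'+\beta(A,A')$, where
$$\beta(A,A')_{ij}(\xi,\eta)=\sum_{a+b=n-1}(-1)^a(\partial_\eta^aA_{ik})(\xi,0)\,(\partial_\xi^bA'_{kj})(0,\eta).$$
Apply $\Lambda$ to $R=K+KR$ and multiply on the left by $1+R$. Since $(1+R)\beta(K,R)=\beta(R,R)$, we get
$$(1+R)(\Lambda K)(1+R)=\Lambda R-\beta(R,R).$$
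Any parameter derivative satisfies $\partial R=(1+R)(\partial K)(1+R)$. This proves (9) and (10).

Also $\partial H=-\operatorname{tr}[(1+R)\partial K]$. By cyclicity of the trace,
$$-\operatorname{tr}[(1+R)\Lambda K]=-\operatorname{tr}\Lambda R=\sum_{a+b=n-1}(-1)^bR^{ab}_{kk}.$$
The last step integrates a total derivative along the diagonal. This proves (11). ∎

Fix $i\ne j$, and put $p=R^{00}_{ij}$, $q=R^{00}_{ji}$ and $\rho^{ab}=R^{ab}_{ii}$. Formula (9) with $k=i$ gives $\rho^{10}+\rho^{01}=H_{uu}+H_u^2$ and
$$R^{10}_{ij}=p_u+H_up,\qquad R^{20}_{ij}=p_{uu}+H_up_u+(H_{uu}+\rho^{10})p,$$
$$R^{01}_{ji}=q_u+H_uq,\qquad R^{02}_{ji}=q_{uu}+H_uq_u+(H_{uu}+\rho^{01})q.$$
Substitute these in (10) with $k=i$ and in $\partial_v\rho^{ab}=-R^{a0}_{ij}R^{0b}_{ji}$. Do the same with $i$ and $j$ exchanged. The result is the Davey–Stewartson system
$$\begin{gathered}
H_{uv}=-pq,\qquad H_{xv}=qp_u-pq_u,\qquad H_{yu}=pq_v-qp_v,\\
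p_x=-p_{uu}-2H_{uu}p,\qquad q_x=q_{uu}+2H_{uu}q,\\
p_y=p_{vv}+2H_{vv}p,\qquad q_y=-q_{vv}-2H_{vv}q,
\end{gathered} \tag{12}$$
together with
$$\partial_vY_i=-(qp_{uu}-p_uq_u+pq_{uu}+3H_{uu}pq)=w_{uu}+3H_{uu}w+3p_uq_u. \tag{13}$$

### Eliminating $p$ and $q$

**Lemma 6.** Let $H,p,q$ be smooth functions with $H_{uv}=-pq\ne0$. Then (12) holds if and only if $\omega=d\log|q/p|$.

*Proof.* Equality of the $du$ and $dv$ components is equivalent to the formulas for $H_{xv}$ and $H_{yu}$ in (12). Assume these formulas. Since $(pq)_u^2-(qp_u-pq_u)^2=4pq\,p_uq_u$, we have
$$p_uq_u=\frac{H_{xv}^2-w_u^2}{4w}. \tag{14}$$
Therefore $\Theta_1=p_{uu}/p+q_{uu}/q+4H_{uu}$.

Put $V_1=(p_x+p_{uu})/p$ and $V_2=(q_x-q_{uu})/q$. The identity $w_x=\partial_uH_{xv}$ says that $V_1+V_2=0$. Equality of the $dx$ components says that $V_2-V_1=4H_{uu}$. It is therefore equivalent to the second line of (12). The $dy$ component corresponds to the third line in the same way. ∎

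This proves part (i).

For part (ii), let a prime denote $\partial_{r_j}$, and set
$$f=R_{jj}^{00},\quad a=R_{jj}^{10},\quad b=R_{jj}^{01},\quad c=R_{jj}^{20}+R_{jj}^{02},\quad d=R_{jj}^{11},$$
$$X=R_{jj}^{30}+R_{jj}^{03},\qquad Z=R_{jj}^{21}+R_{jj}^{12}.$$
By (9),
$$f'=a+b-f^2,\quad(a+b)'=c+2d-f(a+b),\quad c'=X+Z-fc,\quad d'=Z-ab.$$
These relations and (10) give
$$\begin{aligned}
f'''+6f'^2&=X+3Z-4fc-6fd+3a^2+4ab+3b^2,\\
H_{x_jx_j}&=X-Z+2fd-a^2-b^2,\\
Y_j'&=X-fc+ab.
\end{aligned}$$
Hence $4Y_j'=\partial_{r_j}^4H+6H_{r_jr_j}^2+3H_{x_jx_j}$. Insert this, (13) and (14) in $H_{Tr_j}=-\frac13\sum_i\partial_{r_j}Y_i$ to obtain (2). ∎

## 4. Proof of Theorem 2: admissibility

**Step 1: removing the first $m-2$ points.** Let $X_0=\bigcup_{k\le m-2}\{x_k\}\times(r_k,\infty)$. For $x,y\in I$ define
$$\psi=\mathsf K(x,\xi;\cdot)(1-\mathsf K|_{X_0})^{-1},\qquad M(x,\xi;y,\eta)=M_0(x,\xi;y,\eta)+\int_{X_0}\psi\,\mathsf K(\cdot\,;y,\eta).$$
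By the Schur complement formula, $F^{[m]}/F^{[m-2]}$ is the Fredholm determinant of $M-\mathbf 1_{x<y}N_{y-x}$ on the last two half-lines. The analogous statement holds for $F^{[m-1]}/F^{[m-2]}$. If $m=2$, then $M=M_0$ and $F^{[0]}=1$.

We claim that $M$ also satisfies (8), locally uniformly for complex $x,y$ with real parts in $I$. Because the resolvent lies in $\mathcal K$, the components of $\psi$ satisfy $|\psi_k(\zeta)|\le Ce_L(\xi)e^{2m\zeta}$. They also satisfy
$$\psi_k=M_0(x,\xi;x_k,\cdot)+\sum_l\psi_lM_0(x_l,\cdot\,;x_k,\cdot)-\sum_{l<k}\psi_lN_{x_k-x_l}.$$
Induction on $k$ improves the bound to $Ce_L(\xi)e^{-L\zeta}$ for every $L$. The claim now follows from $\int e^{-L\zeta}|N_{y-x_k}(\zeta,\eta)|\,d\zeta\le Ce_L(\eta)$. The same estimates show that $M$ is analytic and satisfies the two heat equations of Lemma 4.

**Step 2: a scalar determinant.** For real $x<y$, put $N=N_{y-x}$ and $\bar M(\eta,\xi)=M(y,\eta;x,\xi)$. By (8) and Tychonoff's uniqueness theorem for the heat equation, the $(x,x)$, $(x,y)$ and $(y,y)$ blocks of $M$ are $N\bar M$, $N\bar MN$ and $\bar MN$. With $\chi_u=\mathbf 1_{(u,\infty)}$, we need the determinant of
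$$\begin{pmatrix}1&\chi_uN\chi_v\\0&1\end{pmatrix}-\begin{pmatrix}\chi_uN\\\chi_v\end{pmatrix}\bar M\begin{pmatrix}\chi_u&N\chi_v\end{pmatrix}.$$
Multiply on the left by the inverse of the first matrix, which has determinant $1$. This gives an operator $1-A$ with $\operatorname{tr}A^n=\operatorname{tr}(\bar MW)^n$, where
$$W=\chi_uN(1-\chi_v)+N\chi_v.$$
The right side is read as an iterated integral, and (8) justifies Fubini's theorem.

The kernel $W$ is $N$ restricted to $\Omega=\{(\xi,\eta):\xi>u\text{ or }\eta>v\}$. A Fredholm series is determined by the traces of powers. Hence $F^{[m]}/F^{[m-2]}=\mathcal D(\Omega)$, where
$$\mathcal D(\Omega)=\sum_{n\ge0}\frac{(-1)^n}{n!}\int_{\Omega^n}\det[\bar M(\eta_k,\xi_l)]_{k,l=1}^n\prod_{k=1}^nN(\xi_k,\eta_k)\,d\xi_k\,d\eta_k. \tag{15}$$
Likewise $\mathcal D(\{\xi>u\})=e^{g(x,u)}/F^{[m-2]}$ and $\mathcal D(\{\eta>v\})=e^{g(y,v)}/F^{[m-2]}$.

**Step 3: the behaviour at $\varepsilon=0$.** Split $\Omega$ into two pieces and parametrize them as follows.

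| Piece | $(\xi,\eta)$ | Range | Measure $N\,d\xi\,d\eta$ |
|---|---|---|---|
| $\Omega_1=\{\xi>u\}$ | $(r+\alpha,\ r+\alpha+\varepsilon\beta)$ | $\alpha>0,\ \beta\in\mathbb R$ | $\gamma(\beta)\,d\alpha\,d\beta$ |
| $\Omega_2=\{\xi\le u,\ \eta>v\}$ | $(r-\varepsilon\alpha,\ r+\varepsilon(z+\beta))$ | $\alpha,\beta>0$ | $\varepsilon\gamma(z+\alpha+\beta)\,d\alpha\,d\beta$ |

These expressions make sense for complex parameters. Let $\nu_1,\nu_2$ be the integrals of $e_1(\xi)e_1(\eta)$ against the absolute values of the two measures. There is $\varepsilon_0>0$, depending only on the constant in (8), such that the Gaussian factors dominate for $|\varepsilon|\le\varepsilon_0$. Then $\nu_1,\nu_2$ are locally bounded.

By Hadamard's inequality, the $n$th term of (15) is at most $n^{n/2}C^n(\nu_1+\nu_2)^n/n!$. So $\mathcal D(\Omega)$ extends analytically to $\varepsilon=0$. Moreover, as long as $\nu_1,\nu_2$ stay bounded,
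$$\mathcal D(\Omega)=\mathcal D(\Omega_1)+O(\nu_2).$$
At $\varepsilon=0$ the value is $e^{g(s,r)}/F^{[m-2]}>0$, so $H$ also extends analytically.

We now check the three limits in (b).

- Let $z\to+\infty$. On the disc $|\varepsilon|\le\varepsilon_0/z$ we have $\nu_2=O(e^{-z^2/4})$. By Cauchy's estimate, the coefficient of $\varepsilon^n$ in $H-g(x,u)$ is $O(z^ne^{-z^2/4})$.
- Let $z\to-\infty$. Use instead the pieces $\{\eta>v\}$ and $\{\xi>u,\eta\le v\}$, parametrized by $(v+\alpha+\varepsilon\beta,v+\alpha)$ and $(r+\varepsilon\alpha,r+\varepsilon(z-\beta))$. The second carries the measure $\varepsilon\gamma(\alpha+\beta-z)\,d\alpha\,d\beta$. After decreasing $\varepsilon_0$, the function $e^{g(y,v)}$ is bounded away from zero on $|\varepsilon|\le\varepsilon_0/|z|$. The same argument then applies to $H-g(y,v)$.
- Let $r\to+\infty$. Then $\nu_1,\nu_2\to0$ uniformly on $|\varepsilon|\le\varepsilon_0$, so $\mathcal D(\Omega)/\mathcal D(\Omega_1)\to1$ uniformly there.

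Finally, $\mathcal D(\Omega_1)$ does not depend on $\varepsilon$. The piece $\Omega_2$ has total measure $\varepsilon\Phi(z)$ and collapses to the point $(r,r)$ at $\varepsilon=0$. So the coefficient of $\varepsilon$ in $H$ has the form $-c(s,r)\Phi(z)$. Since $\Phi(z)+z\to0$ as $z\to-\infty$, the second limit in (b) forces $c=g_r$.

Thus $H^{[m]}$ is admissible. It solves $d\omega=0$ by Theorem 1.

## 5. Proof of Theorem 2: uniqueness

The function $g$ is nondecreasing and nonconstant in $r$. Choose an open rectangle $U$ of values $(s,r)$ on which $a:=g_r>0$. We work near $U\times\mathbb R\times\{\varepsilon=0\}$, and a prime now denotes $\partial_z$. In the coordinates (4),
$$\partial_v=\varepsilon^{-1}\partial_z,\qquad\partial_y=\frac{\varepsilon\partial_\varepsilon-z\partial_z}{2\varepsilon^2},\qquad\partial_u+\partial_v=\partial_r,\qquad\partial_x+\partial_y=\partial_s.$$

**Step 1: recovering $p$ and $q$.** Let $H=\sum_n\varphi_n\varepsilon^n$ be any admissible solution. Condition (a), with $\Phi''=\gamma$ and $\Phi-z\Phi'=2\gamma$, gives
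$$w=\frac{a\gamma}\varepsilon+O(1),\qquad H_{yu}=\frac{a\gamma'}{\varepsilon^2}+O(\varepsilon^{-1}),\qquad H_{xv}-H_{yu}=\partial_sH_v-\partial_rH_y=\frac{a_r\gamma}\varepsilon+O(1).$$
Here $O(\varepsilon^k)$ means $\varepsilon^k$ times an analytic function. It follows that $\Theta_2=\varepsilon^{-2}(z^2/4-1/2)+O(\varepsilon^{-1})$. Also
$$\Theta_1-\Theta_2=\frac{(\partial_u-\partial_v)w_r}{w}+\frac{H_{xv}^2-H_{yu}^2-w_r(w_u-w_v)}{2w^2}+4(\partial_u-\partial_v)H_r=O(1),$$
because the first two terms have the opposite polar parts $\mp2a_r\gamma'/(\varepsilon a\gamma)$. Consequently,
$$\omega=\Big(\frac{a_r}a+O(\varepsilon)\Big)dr+\Big(\frac z2+O(\varepsilon)\Big)dz+O(1)\,ds+\Big(\frac1\varepsilon+O(1)\Big)d\varepsilon.$$

By the Poincaré lemma, $\omega=d\theta$ with $\theta=\log(\varepsilon a/\gamma)+\sigma$. Here $\sigma$ is analytic, and $\sigma_0=\sigma|_{\varepsilon=0}$ depends only on $s$. By Lemma 6, the functions $p=-\sqrt w\,e^{-\theta/2}$ and $q=\sqrt w\,e^{\theta/2}$ satisfy (12). Put
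$$P=-\varepsilon e^{\sigma_0/2}p=\sum_{n\ge0} P_n\varepsilon^n,\qquad Q=e^{-\sigma_0/2}q=\sum_{n\ge0} Q_n\varepsilon^n.$$
These are analytic, with $P_0=\gamma$, $Q_0=a$ and $PQ=\varepsilon w=H_{rz}-\varepsilon^{-1}H_{zz}$.

Let $\kappa=\frac12\,d\sigma_0/ds$ and $D=\varepsilon(\partial_v^2-\partial_u^2)=2\partial_r\partial_z-\varepsilon\partial_r^2$. Note that $DH=O(\varepsilon)$. Adding the $x$- and $y$-equations in (12) gives
$$\varepsilon(P_s-\kappa P)=DP+2(DH)P,\qquad-\varepsilon(Q_s+\kappa Q)=DQ+2(DH)Q. \tag{16}$$

**Step 2: induction on the coefficients.** Take two admissible solutions, and let $\delta$ denote the difference of corresponding quantities. Suppose that $\varphi_k$ for $k\le n$, and $P_k,Q_k$ for $k<n$, agree on $U\times\mathbb R$. This holds for $n=1$. The $y$-equations in (12) and the formula for $PQ$ give
$$\delta P_n''+\tfrac z2\delta P_n'-\tfrac{n-1}2\delta P_n=0,\qquad\delta Q_n''-\tfrac z2\delta Q_n'+\tfrac n2\delta Q_n=0, \tag{17}$$
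$$\delta\varphi_{n+1}''=-a\,\delta P_n-\gamma\,\delta Q_n. \tag{18}$$

The function $f=\gamma\,\delta Q_n$ solves $f''+\frac z2f'+\frac{n+1}2f=0$. A basis of solutions of this equation is $\int_0^\infty k^ne^{-k^2\pm ikz}\,dk$. By the Riemann–Lebesgue lemma, $f\to0$ as $z\to\pm\infty$.

A basis of solutions of the first equation in (17) is $J(z),J(-z)$, where
$$J(z)=\int_0^\infty b^{n-1}\gamma(z-b)\,db.$$
The function $J$ tends to $0$ at $-\infty$, and to $1$ or $+\infty$ at $+\infty$. If $\delta P_n\neq0$, then by (18) $\delta\varphi_{n+1}''$ has a nonzero, possibly infinite, limit at one end. This contradicts (b), which gives $\delta\varphi_{n+1}\to0$ at both ends. Hence $\delta P_n=0$.

When $n=1$, the coefficient of $\varepsilon$ in the first equation of (16) gives $-\gamma\,\delta\kappa=2\partial_r\delta P_1'=0$. So $\delta\kappa=0$ from the first step on.

The coefficient of $\varepsilon^n$ in the second equation of (16) now gives $\partial_r\delta Q_n'=0$. Differentiating the second equation of (17) in $r$ then gives $\partial_r\delta Q_n=0$.

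By (18) and the limit $z\to+\infty$, the function $\delta\varphi_{n+1}$ is independent of $r$ on $U\times\mathbb R$. By analyticity it is independent of $r\in\mathbb R$. The third limit in (b) gives $\delta\varphi_{n+1}=0$, and then (18) gives $\delta Q_n=0$. This completes the induction.

The two solutions therefore agree on an open set. They are analytic on a connected domain, so they agree everywhere. ∎

## 6. Proof of Theorem 3

Let $G(t;u,v)$ be the probability in (6). Put $t_1=0$, $t_2=t\ge4$, and in this section $\varepsilon=1/t$. By [PS], $G=\det(1-K)$ on $L^2(u,\infty)\oplus L^2(v,\infty)$, where
$$K_{ij}(\xi,\eta)=\int_0^\infty e^{-\lambda(t_i-t_j)}\operatorname{Ai}(\xi+\lambda)\operatorname{Ai}(\eta+\lambda)\,d\lambda\qquad(i\ge j),$$
and $\int_0^\infty$ is replaced by $-\int_{-\infty}^0$ for $i<j$. Inserting the contour integral for $\operatorname{Ai}$ gives, in all cases,
$$K_{ij}(\xi,\eta)=\int_{1+i\mathbb R}\frac{d\alpha}{2\pi i}\int_{-1+i\mathbb R}\frac{d\beta}{2\pi i}\ \frac{e^{\alpha^3/3-\xi\alpha-\beta^3/3+\eta\beta}}{\alpha+t_i-\beta-t_j}. \tag{19}$$
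The numerator has Gaussian decay on the contours. For $i\ne j$, the remaining factor is $\varepsilon/(\pm1+\varepsilon(\alpha-\beta))$. It is smooth in $\varepsilon\in[0,1/4]$, and each of its derivatives is polynomially bounded in $\alpha,\beta$.

**Step 1: an integral for the bracket.** For $n$ pairs of variables on these contours, set
$$\pi_a=\sum_k(\alpha_k^a-\beta_k^a),\qquad\Delta=\det\Big[\frac1{\alpha_k-\beta_l}\Big]_{k,l=1}^n.$$
Define
$$\langle\Psi\rangle_s=\sum_{n\ge0}\frac{(-1)^n}{n!^2}\int\Psi\,\Delta^2\,e^{\pi_3/3-s\pi_1}\prod_{k=1}^n\frac{d\alpha_k\,d\beta_k}{(2\pi i)^2}. \tag{20}$$
For polynomial $\Psi$, this converges absolutely by Hadamard's inequality.

Insert (19) in the Fredholm series of the Airy kernel on $(s,\infty)$. The space integrals produce $\prod_ke^{-s(\alpha_k-\beta_k)}/(\alpha_k-\beta_k)$. Antisymmetrization replaces $\prod_k(\alpha_k-\beta_k)^{-1}$ by $\Delta/n!$. Hence $\langle1\rangle_s=F_2(s)$, and $\langle\pi_1^n\rangle_s=(-1)^nF_2^{(n)}(s)$.

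For $k\ge-1$ consider the vector field $V=\sum_l(\alpha_l^{k+1}\partial_{\alpha_l}+\beta_l^{k+1}\partial_{\beta_l})$. It satisfies $V\pi_a=a\pi_{a+k}$. Cauchy's product formula for $\Delta$ gives
$$\operatorname{div}V+V\log\Delta^2=\sum_{a+b=k}\pi_a\pi_b .$$
Integration by parts along $V$ in (20) therefore yields (5). Give $\pi_a$ weight $a$. Since (5) lowers the weight, it determines all brackets from those of $\pi_1^n$. So (20) is the bracket defined in the introduction.

**Step 2: the expansion.** Treat the Fredholm series of $G$ in the same way, with variables $\alpha,\beta$ for the first point and $\tilde\alpha,\tilde\beta$ for the second. Cauchy's formula factors the full determinant as $\Delta\tilde\Delta\,\Xi$, where
$$\Xi=\prod_{k,l}\frac{(t+\tilde\alpha_l-\alpha_k)(t+\tilde\beta_l-\beta_k)}{(t+\tilde\beta_l-\alpha_k)(t+\tilde\alpha_l-\beta_k)}.$$
Thus $G$ is the integral of $\Xi$ against two copies of (20), with $s=u$ and $s=v$.

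We may differentiate termwise on $0\le\varepsilon\le1/4$. Indeed, by Hadamard's inequality the $d$th derivative of the $n$th Fredholm term is at most $C_d^nn^{d+n/2}/n!$. Expanding the four logarithms shows that the Taylor series of $\log\Xi$ in $\varepsilon$ is the exponent in (6). This proves (6).

The substitution $(\alpha,\beta)\mapsto(-\beta,-\alpha)$ preserves the measure in (20) and sends $\pi_a$ to $(-1)^{a+1}\pi_a$. Applying it to both sets of variables shows that the series (6) is even in $t$. Write it as
$$F_2(u)F_2(v)+\sum_{n\ge1}c_{2n}(u,v)\,t^{-2n}.$$

**Step 3: the integrals of the coefficients.** Let $\Psi$ be a nonconstant monomial of weight $W$. Induction using (5) shows that $\langle\Psi\rangle_s$ is an integer combination of terms
$$s^kF_2^{(j)}(s),\qquad j\ge1,\qquad 2k+j=W-3l,\qquad l\in\mathbb Z_{\ge0}.$$
Terms with $l=0$ arise only from the first term on the right of (5), which preserves the number of factors. So a term with $l=0$ and $j=1$ occurs only for $\Psi=\pi_{2k+1}$, and it equals $-s^kF_2'$.

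By integration by parts, $\int s^kF_2^{(j)}\,ds$ is an integer multiple of $\mu_a$ with $a=k-j+1$, and it vanishes if $a<0$. Here
$$2a=W-1-3(l+j-1).$$
Each term of $c_{2n}$ is a rational multiple of a product of two such brackets, of total weight $2n$. Hence $\iint c_{2n}$ is a rational combination of products $\mu_a\mu_b$ with $n-1-a-b\in3\mathbb Z_{\ge0}$. The terms with $a+b=n-1$ come only from $\pi_{2a+1}\tilde\pi_{2b+1}$. This shows that $C_{2n}:=\iint c_{2n}$ has the form (7).

**Step 4: integrating the expansion.** Hoeffding's identity says that
$$\operatorname{Cov}(\mathcal A_2(0),\mathcal A_2(t))=\iint\big(G(t;u,v)-F_2(u)F_2(v)\big)\,du\,dv.$$
The integrand is at most $\sqrt{\varrho(u)\varrho(v)}$ in absolute value, where $\varrho=\min(F_2,1-F_2)$. The Painlevé II formula for $F_2$ and the asymptotics of the Hastings–McLeod solution [TW1] give the standard bounds
$$\varrho(s)+|F_2^{(j)}(s)|\le C_j\exp(-cs_-^3-cs_+^{3/2})\qquad(j\ge1).$$
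Put $\ell=(\log t)^{2/5}$. Outside the square $[-\ell,\log t]^2$, the Hoeffding integrand and each $c_{2n}$ contribute less than any power of $1/t$.

Inside the square, (19) expresses $K$ as an integral of rank-one operators. This gives the trace norm bounds $\|\partial_\varepsilon^kK\|_1\le C_ke^{2\ell}$. At $\varepsilon=0$, $K$ is a direct sum of two positive Airy kernels, each with trace at most
$$\int_{-\ell}^\infty(\xi+\ell)\operatorname{Ai}(\xi)^2\,d\xi\le C(1+\ell^2).$$
Hence $\|K\|_1\le C(1+\ell^2)$ for $0\le\varepsilon\le1/t$.

By the bound $|\det(1-K)|\le e^{\|K\|_1}$ and Cauchy's estimate, the $k$th Fréchet derivative of the determinant has norm at most $C_ke^{\|K\|_1}$. So for each $d$, uniformly on the square and for $0\le\varepsilon\le1/t$,
$$|\partial_\varepsilon^dG|\le C_d\,e^{C\ell^2+2d\ell}=t^{o(1)}.$$
The square has area $t^{o(1)}$, so the integrated Taylor remainder of order $d$ is at most $t^{-d+o(1)}$. Since $d$ is arbitrary, the covariance has the stated expansion. ∎

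As a check, (5) and (6) give, with $f=F_2'$,
$$c_2=f(u)f(v),\qquad c_4=(u+v)f(u)f(v)+\tfrac12f'(u)f'(v),$$
$$c_6=\big(u^2+\tfrac{10}3uv+v^2\big)f(u)f(v)+3\big(f'(u)f(v)+f(u)f'(v)\big)+(u+v)f'(u)f'(v)+\tfrac16f''(u)f''(v).$$
These agree with [ST].
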